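\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\def\Z{\mathbb{Z}}
\def\Pr{\mathbb{P}}
\def\eps{\varepsilon}
\def\lra{\leftrightarrow}
\def\bG{\overline{G}}
\def\bV{\overline{V}}
\def\bB{\overline{B}}
\def\bPhi{\overline{\Phi}}
\def\bmu{\overline{\mu}}
\def\btau{\overline{\tau}}
\def\KK{\mathcal{K}}
\def\UU{\mathcal{U}}
\DeclareMathOperator{\Cay}{Cay}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[A one-ended Cayley graph with $p_u=1$]{One end need not survive percolation:\\ a Cayley graph with $p_u=1$ via sparse fillings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a finitely generated one-ended group such that, on each of its Cayley graphs and for every $p<1$, the probability that two vertices are connected in Bernoulli$(p)$ bond or site percolation is exponentially small in their distance. Hence there are infinitely many infinite clusters for all $p\in(p_c,1)$. This gives a negative answer to the question of Benjamini and Schramm (1996) whether $p_u<1$ on every transitive graph with one end, and shows that finite presentability cannot be dropped from the theorem of Babson and Benjamini (1999). As applications, the absence of non-constant harmonic Dirichlet functions can be destroyed by percolation with $p$ arbitrarily close to 1, and the free Ising model on a one-ended Cayley graph can have exponentially decaying correlations at every positive temperature. The group is a limit of virtually free groups. Our main tool says that exponential decay of connectivity persists when long relations are imposed on thinly spread factors of an amalgamated product.
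\end{abstract}

\maketitle

\section{Introduction and results}\label{s.intro}

Removing a small random fraction of the edges is one of the gentlest ways to perturb an infinite graph, and much of percolation theory beyond $\Z^d$ is about what such a perturbation can destroy. Take an infinite transitive graph, and keep each edge independently with probability $p$. {\it Which large-scale features of the graph are still present in the infinite clusters, at least when $p$ is close to 1?} The basic notions and inequalities that we use can be found in \cite{Grimm,LPbook}.

For features controlled by finite cutsets, the answers have been positive. The study of random walk properties was begun in \cite{BLS}. Pete \cite{Pete} proved that the clusters inherit anchored isoperimetric inequalities on $\Z^d$ for all $p>p_c$, and, for $p$ close to 1, on any bounded degree graph where the number of minimal cutsets grows at most exponentially with their size. Infinite clusters exist for some $p<1$ on every transitive graph of superlinear growth \cite{DGRSY}. Very recently, transience \cite{DERST} and anchored isoperimetry \cite{DLRSV} were shown to be inherited on all transitive graphs, throughout the supercritical phase. This paper is about a basic feature that is not of this kind, namely having one end. We show that it need not be inherited for any $p<1$.
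\medskip

An infinite connected locally finite graph has {\bf one end} if removing a finite set of vertices always leaves exactly one infinite component. For Cayley graphs, this depends only on the group. In Bernoulli$(p)$ percolation on a transitive graph, the number of infinite clusters is an a.s.~constant, equal to $0$, $1$ or $\infty$ \cite{NS}. The {\bf critical point} $p_c$ is the infimum of the $p$ for which it is not $0$, and the {\bf uniqueness threshold} $p_u$ is the infimum of the $p$ for which it is $1$. A graph with infinitely many ends has $p_u=1$, because finite cutsets keep separating the clusters. Benjamini and Schramm \cite[Question 3]{BS96} asked whether $p_u<1$ for every transitive graph with one end. The answer is no:

\begin{theorem}\label{t.main}
There is a finitely generated one-ended group $\Gamma$ with the following property. If $X$ is a connected bounded degree graph quasi-isometric to $\Gamma$, then for bond or site percolation on $X$ with any $p<1$, there are $K,\kappa>0$ such that
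\begin{equation}\label{e.main}
\Pr_p(x\lra y)\leq K\exp\bigl(-\kappa\dist(x,y)\bigr)\qquad\text{for all vertices }x,y.
\end{equation}
In particular, every Cayley graph of $\Gamma$ has $p_c<p_u=1$: there are a.s.~infinitely many infinite clusters for each $p\in(p_c,1)$.
\end{theorem}

A positive answer is known in many cases. Amenable graphs have $p_u=p_c$ \cite{BK,GKN}, so there the question is settled by \cite{DGRSY}. Babson and Benjamini \cite{BaB} proved $p_u<1$ for finitely presented one-ended groups, where minimal cutsets are coarsely connected and a Peierls argument applies; see also Tim\'ar \cite{Tim}. The inequality also holds for one-ended planar transitive graphs \cite{BS01}, for products of infinite graphs \cite{HPS}, and for Kazhdan groups and lamplighter groups \cite{LS}. Two other central problems of \cite{BS96}, the absence of percolation at $p_c$ and the inequality $p_c<p_u$ on non-amenable graphs, received positive solutions in the recent preprints \cite{OAIa,OAIb}. By Theorem~\ref{t.main}, the non-uniqueness phase can fill the whole interval $(p_c,1)$ even on a one-ended graph.

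Our first application is to the potential theory of random walks. A {\bf harmonic Dirichlet function} is a harmonic function whose gradient is square summable. Gaboriau \cite{Gab05} proved that if a Cayley graph has no non-constant functions of this kind, then neither does the infinite cluster in the uniqueness phase. However, there may be no $p<1$ for which the property is inherited:

\begin{corollary}\label{c.HD}
Every harmonic Dirichlet function on a Cayley graph of $\Gamma$ is constant. On the other hand, for each $p\in(p_c,1)$, a.s.~every infinite cluster of bond percolation has infinitely many ends and carries non-constant harmonic Dirichlet functions.
\end{corollary}

The second application is to the Ising model, which behaves on $\Gamma$ as it does on a tree.

\begin{corollary}\label{c.Ising}
On any Cayley graph of $\Gamma$, the free Ising state has exponentially decaying two-point correlations at every inverse temperature $\beta<\infty$, although $\beta_c<\infty$. Hence, for all $\beta>\beta_c$, it differs from the average of the plus and minus states.
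\end{corollary}

We obtain $\Gamma$ as a limit of virtually free groups, each a quotient of the previous one. The estimate (\ref{e.main}) is easy for each of them. To get one end in the limit, we have to destroy all finite cutsets by adding new cycles. It is not enough to make these cycles long, since percolation on a finite graph of large girth may well have a giant cluster, which joins vertices that used to be separated. We will therefore add cycles only inside subgroups that are so thinly spread that a cluster meets them in a finite set.

To state this precisely, let $G$ be a group with identity $o$ and a finite generating list $S$. The graph $\Cay(G,S)$ has an edge $(x,s)$ between $x$ and $xs$ for each $x\in G$ and $s\in S$, so multiple edges are allowed. Write $|x|=\dist(o,x)$ and $B(r)=\{x:|x|\leq r\}$, and let $\tau^G_p(x):=\Pr_p(o\lra x)$ for bond percolation. A quotient of $G$ always carries the image of $S$. The {\bf growth rate} of a subgroup $V$ is
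$$
\gr(V):=\limsup_{r\to\infty}\frac1r\log|V\cap B(r)|.
$$
Suppose now that
\begin{equation}\label{e.amalgam}
G=V_1*_CV_2*_CV_3
\end{equation}
is the free product of three groups, amalgamated over a common {\it finite} subgroup $C$. Given normal subgroups $N_i\lhd V_i$ with $N_i\cap C=\{o\}$, set $\bV_i:=V_i/N_i$. We call
$$
\bG:=\bV_1*_C\bV_2*_C\bV_3
$$
a {\bf filling} of $G$, and denote the quotient map by $\pi:G\to\bG$. The filling {\bf avoids} a set $E\subset G\setminus\{o\}$ if each $N_i$ is disjoint from $E$. A statement holds {\bf for all deep fillings} if, for some finite $E$, it holds for all fillings that avoid $E$. We have {\bf arbitrarily deep} fillings of some type if every finite $E$ is avoided by one of them. The probabilistic part of the construction is the following.

\begin{theorem}\label{t.filling}
Let $G$ be as in (\ref{e.amalgam}), and let $0<p<q<1$. Assume that $\tau^G_q(x)\leq Ke^{-\kappa|x|}$ for all $x\in G$, and let $0<\kappa'<\kappa-2\max_i\gr(V_i)$. Then all deep fillings satisfy
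$$
\tau^{\bG}_p(x)\leq Ke^{-\kappa'|x|}\qquad\text{for all }x\in\bG.
$$
\end{theorem}

The constant $K$ does not change, and the losses in $q$ and $\kappa$ can be made small, so the theorem can be applied infinitely many times. For this we need a supply of splittings whose factors have small growth rate. Write $\Z_2^n$ for $(\Z/2\Z)^n$. Say that $G=A_1*_CA_2*_CA_3$ is an amalgam of {\bf level $n$} if the $A_i$ are finite, $C\cong\Z_2^n$, and $C$ is contained in a copy of $\Z_2^{n+2}$ in each of $A_1$ and $A_2$, and in a copy of $\Z_2^{n+3}$ in $A_3$.

\begin{proposition}\label{p.split}
Let $G=A_1*_CA_2*_CA_3$ be an amalgam of level $n$, with any finite generating list, and let $\eps>0$. Then $G$ has another splitting $G=V_1*_{C'}V_2*_{C'}V_3$, with $C<C'\cong\Z_2^{n+1}$ and $\gr(V_i)<\eps$ for all $i$. This splitting has arbitrarily deep fillings that are amalgams of level $n+1$ over $C'$, after reordering the factors.
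\end{proposition}

So the amalgamated subgroup doubles in each step, which forces the limit group to have one end.

Alternately enlarging the edge groups of a splitting and passing to quotients of its vertex groups is an idea of Dunwoody \cite{Dun93,Dun98}, and limits with widely separated scales of relations are familiar from \cite{OOS}. The new point is that the vertex groups can be made sparse, and that percolation then hardly notices the quotient. We also use several standard ideas: recursions for percolation on tree-like graphs, as in \cite{Spa}; absorbing a rare local enhancement into a small increase of $p$, in the spirit of \cite{AG}; and the passage from a finite-size estimate to exponential decay, which goes back to \cite{Ham,Simon}.
\medskip

\noindent{\bf Organization of paper.} Section~\ref{s.amalgam} describes how a Cayley graph is laid out along the tree of an amalgam. Section~\ref{s.filling} proves Theorem~\ref{t.filling}, and Section~\ref{s.split} proves Proposition~\ref{p.split}. In Section~\ref{s.limit} we build $\Gamma$ and deduce Theorem~\ref{t.main} and its corollaries.
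\medskip

\noindent{\bf Some open problems.} Is there an algebraic characterization of the groups with $p_u=1$? If $p_u=1$ for a Cayley graph, does (\ref{e.main}) follow for all $p<1$ under some natural extra hypothesis? (Some hypothesis is needed, as $\Z^2*\Z$ shows.) Can a one-ended group with $p_u=1$ be residually finite, or simple?

\section{Percolation on amalgamated products}\label{s.amalgam}

Throughout this section, $G$ is as in (\ref{e.amalgam}). We will use the following facts; see \cite{Serre} for the first two.

\begin{itemize}
\item[\bf(a)] A product $x_1\cdots x_\ell$ is {\bf reduced} if each {\bf syllable} $x_j$ lies in some $V_i\setminus C$, and consecutive syllables come from different factors. Every $x\in G\setminus C$ is a reduced product, and the number of syllables $\|x\|$ depends only on $x$. A non-empty reduced product is never in $C$, and it lies in no factor if $\ell\geq2$. Setting $\|x\|=0$ on $C$, we have $\|xy\|\leq\|x\|+\|y\|$.
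\item[\bf(b)] Joining each coset $xC$ to the three cosets $xV_i$ gives a tree $T$, on which $G$ acts from the left. We call the vertices $xC$ {\bf hubs}, and the others {\bf factor vertices}. The distance between the hubs $C$ and $xC$ is $2\|x\|$.
\item[\bf(c)] If $U\subset G$ is finite, then for all deep fillings, $\pi$ is injective on $U$, and $\pi(U)\cap\bV_i=\pi(U\cap V_i)$ for each $i$.
\end{itemize}

To see (c), write each element of $(U\cup U^{-1}U)\setminus C$ as a reduced product, and let $E$ be the union of the cosets $x_jC$ over all syllables that occur. In a filling that avoids $E$, no $\pi(x_j)$ lies in $C$. So these products remain reduced, and (c) follows from (a).

The generators in $S$ will usually have many syllables, so we need to thicken the hubs to get cutsets in the Cayley graph. A hub is {\bf between} $h$ and $h'$ if it lies on the geodesic of $T$ from $h$ to $h'$, endpoints included.

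\begin{lemma}\label{l.bags}
For every finite $F\subset G$ there is a finite set $Z\supset F\cup S\cup\{o\}$, with $CZ=Z$, that has the following property. Call $Z_h:=xZ$ the {\bf bag} of the hub $h=xC$. Then
\begin{equation}\label{e.tree}
Z_h\cap Z_{h'}\subset Z_{h''}\qquad\text{whenever $h''$ is between $h$ and $h'$.}
\end{equation}
The same holds in every filling, with $\pi(Z)$ in place of $Z$.
\end{lemma}

\begin{proof}
Take a finite subtree $T_0\subset T$ containing the hubs $f^{-1}C$ for all $f\in F\cup S\cup\{o\}$. Define $Z$ by letting $Z^{-1}$ be the union of the hubs of $T_0$, viewed as cosets. We have $y\in xZ$ if and only if $xC\in yT_0$. So the hubs whose bags contain $y$ are exactly the hubs of a subtree, which gives (\ref{e.tree}). In a filling, $\pi(Z)^{-1}$ is the union of the hubs of the subtree $\pi(T_0)$, and the same argument applies.
\end{proof}

We {\bf assign} the edge $(x,s)$ of the Cayley graph to the hub $xC$. Both of its endpoints lie in the bag of that hub. Note also that every vertex lies in at most $|Z|$ bags. For a factor vertex $v$, let $W_v$ be the union of the bags of the hubs adjacent to $v$. Thus $W_v=xV_iZ$ if $v=xV_i$. The next lemma uses only (\ref{e.tree}), so it holds in all fillings, too.

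\begin{lemma}\label{l.paths}
{\bf (i)} A path in the Cayley graph from $Z_h$ to $Z_{h'}$ meets the bag of every hub between $h$ and $h'$.

{\bf (ii)} Two consecutive visits of a path to $W_v$ lie in a common bag.
\end{lemma}

\begin{proof}
(i) List $h$, then the hubs to which the successive edges of the path are assigned, then $h'$. The bags of two consecutive terms share a vertex of the path. Any hub between $h$ and $h'$ is between some two consecutive terms, so (\ref{e.tree}) applies.

(ii) Consider the part of the path between the two visits. If two consecutive edges of it were assigned to hubs in different components of $T\setminus\{v\}$, then their common vertex would lie in $W_v$, by (\ref{e.tree}). Hence all its edges are assigned to hubs in a single component. Let $h$ be the neighbor of $v$ in that component. Each of the two visits lies in the bag of a hub in this component and also in the bag of a neighbor of $v$. By (\ref{e.tree}), both lie in $Z_h$.
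\end{proof}

\begin{lemma}\label{l.finite}
If $V_1,V_2,V_3$ are finite, then for every $p<1$ there are $K,\kappa>0$ such that $\tau^G_p(x)\leq Ke^{-\kappa|x|}$ for all $x\in G$.
\end{lemma}

\begin{proof}
Let $x\neq o$. By Lemma~\ref{l.paths}, any path from $o$ to $x$ meets the bags of the $\|x\|+1$ hubs between $C$ and $xC$. A bag is incident to at most $2|S||Z|$ edges, and an edge is incident to at most $2|Z|$ bags. So we can select at least $(\|x\|+1)/(4|S||Z|^2)$ of these bags that are incident to pairwise disjoint sets of edges. Independently for each of them, all incident edges are closed with probability at least $(1-p)^{2|S||Z|}$, and this prevents $o\lra x$. Since the factors are finite, $|x|$ is at most a constant times $\|x\|+1$, and the claim follows.
\end{proof}

We also record a standard comparison. Let $\psi_\ell(\eta):=1-(1-\eta^{1/\ell})^\ell$. This is less than 1 for $\eta<1$, and tends to $0$ as $\eta\to0$.

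\begin{lemma}\label{l.compare}
Let $(L_j)$ be a family of subgraphs of some graph. Suppose that each $L_j$ has at most $\ell$ edges, and each edge belongs to at most $\ell$ of the $L_j$. Keep each $L_j$ independently, with probability at most $\eta$. Then the set of edges of the kept subgraphs is stochastically dominated by Bernoulli$(\psi_\ell(\eta))$ bond percolation.
\end{lemma}

\begin{proof}
For each pair $(j,e)$ with $e\in L_j$, toss an independent coin with success probability $\eta^{1/\ell}$. All the coins of $L_j$ succeed with probability at least $\eta$, independently over $j$. Some coin of $e$ succeeds with probability at most $\psi_\ell(\eta)$, independently over $e$.
\end{proof}

\section{Survival of exponential decay under deep fillings}\label{s.filling}

We first compare finitely many connection probabilities, and then extend the comparison to all distances.

\begin{proposition}\label{p.local}
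Let $G$ be as in (\ref{e.amalgam}), let $0<p<q<1$, and assume that
\begin{equation}\label{e.sparse}
\sum_{u\in V_i}\tau^G_q(u)<\infty\qquad\text{for }i=1,2,3.
\end{equation}
If $F\subset G$ is finite, then all deep fillings satisfy $\tau_p^{\bG}(\pi(f))\leq\tau_q^G(f)$ for all $f\in F$.
\end{proposition}

An infinite cluster visits infinitely many translates of the $V_i$, and in some of them it will use a new cycle, so a union bound is of no use here. Instead, we will write a recursion for the connections inside one bag in $\bG$, and show that a slightly enhanced percolation on $G$ gives a supersolution.

\begin{proof}
Take $Z\supset F$ from Lemma~\ref{l.bags}. By Fact (c), we may assume that $\pi$ is injective on $Z$, and we identify $Z$ with $\pi(Z)$.

We work with probability laws on the partitions of $Z$. All our laws will be invariant under the left action of $C$, so they can be transported unambiguously to any bag, in $G$ or in $\bG$. Partitions are ordered by coarsening, with the partition into singletons at the bottom and the one-block partition at the top. We write $\mu\preceq\nu$ for stochastic domination, and $\mu\vee\nu$ for the law of the join of two independent samples. The operation $\vee$ is monotone in both arguments.

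Let $\lambda$ be the law of the partition of $Z$ generated by the open edges assigned to the hub $C$, at parameter $p$. This law is the same in $G$ and in $\bG$. In both groups, connectivity in Bernoulli$(p)$ percolation can be described as follows: each hub gets an independent partition of its bag with law $\lambda$, and two vertices are connected if they are joined by a {\bf chain}, i.e., a sequence of blocks in which consecutive blocks intersect.

\smallskip
\noindent{\it The enhanced model.} Let $\omega$ be the law that gives the one-block partition with probability $\eta>0$, and the partition into singletons otherwise. Set
$$
\lambda^+:=\lambda\vee\omega\vee\omega\vee\omega.
$$
The {\bf enhanced model} on $G$ uses $\lambda^+$ instead of $\lambda$ at every hub. In other words, on top of Bernoulli$(p)$ percolation, each bag is wired independently with probability at most $3\eta$. Fix a finite connected subgraph $L$ of $\Cay(G,S)$ that contains $Z$, and a representative $x$ for each hub. Wiring the bag $xZ$ creates no more connections than opening all of $xL$, and each edge lies in boundedly many translates of $L$. So, by Lemma~\ref{l.compare}, we can fix $\eta>0$ so small that
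\begin{equation}\label{e.enh}
\Pr_{\rm enh}(x\lra y)\leq\tau_q^G(x^{-1}y)\qquad\text{for all }x,y\in G.
\end{equation}

\smallskip
\noindent{\it The recursion.} Let {\bf branch} $i$ be the component of $T\setminus\{C\}$ that contains the vertex $V_i$. In the enhanced model, let $\mu_i$ be the law of the partition of $Z$ induced by chains that use only hubs in branch $i$. By (\ref{e.tree}), a chain between two points of $Z$ can be cut at points of $Z$ into pieces, each of which uses only the hub $C$ or only one branch. Hence the whole enhanced model induces on $Z$ a partition with law
\begin{equation}\label{e.total}
\lambda^+\vee\mu_1\vee\mu_2\vee\mu_3.
\end{equation}

Given a law $\nu$, the {\bf star model} on $V_iZ$ puts an independent partition with law $\nu$ on the bag $uZ$ of each hub $uC\neq C$ with $u\in V_i$. Let $\Phi_i(\nu)$ be the law of the partition of $Z$ induced by chains in this model. Define $\bPhi_i(\nu)$ in the same way in the filling, using $\bV_i$. Both maps are monotone in $\nu$.

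From now on, $\{i,j,k\}=\{1,2,3\}$. Split the hubs of branch $i$ into families, one for each hub $uC\neq C$ with $u\in V_i$: the family consists of $uC$ and the translates by $u$ of branches $j$ and $k$. As in (\ref{e.total}), it induces on $uZ$ a partition with law
$$
\nu_i:=\lambda^+\vee\mu_j\vee\mu_k,
$$
and different families do so independently. By (\ref{e.tree}), the bags of this family meet $Z$ and the bags of the other families only inside $uZ$. Therefore
\begin{equation}\label{e.fixed}
\mu_i=\Phi_i(\nu_i).
\end{equation}
In the filling we use ordinary Bernoulli$(p)$ percolation. Let $\bmu_i^{\,n}$ be the law of the partition of $Z$ induced by the hubs of branch $i$ that are within distance $2n$ of $C$. Then $\bmu_i^{\,0}$ is concentrated on the partition into singletons, and the same decomposition gives
\begin{equation}\label{e.rec}
\bmu_i^{\,n+1}=\bPhi_i\bigl(\lambda\vee\bmu_j^{\,n}\vee\bmu_k^{\,n}\bigr).
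\end{equation}

\smallskip
\noindent{\it Comparing the two stars.} We claim that all deep fillings satisfy
\begin{equation}\label{e.super}
\bPhi_i(\nu_i)\preceq\mu_i\vee\omega\qquad\text{for }i=1,2,3.
\end{equation}
Let $\delta_i$ be the probability that $\mu_i$ gives to the partition into singletons. It is positive, because only finitely many bags meet $Z$, and each of them is partitioned into singletons with positive probability.

Let $\KK$ be the set of vertices connected to $Z$ in the star model on $V_iZ$ with law $\nu_i$. This star model is realized inside the enhanced model. Writing $\tau=\tau_q^G$, we get from (\ref{e.enh}), the Harris inequality and (\ref{e.sparse}) that
$$
\mathbb{E}|\KK|\leq\sum_{z,z'\in Z}\,\sum_{u\in V_i}\tau(z^{-1}uz')
\leq\sum_{z,z'\in Z}\frac1{\tau(z)\tau(z')}\sum_{u\in V_i}\tau(u)<\infty.
$$
Choose a finite set $Y$ with $Z\subset Y\subset V_iZ$ and $\Pr(\KK\not\subset Y)\leq\eta\delta_i$. The elements $u\in V_i$ for which $uZ$ meets $Y$ form the finite set $U:=V_i\cap YZ^{-1}$. It is a union of hubs, and $Y\subset UZ$. The partitions at these hubs determine whether $\KK\subset Y$, and, on this event, they also determine the partition induced on $Z$.

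By Fact (c), for all deep fillings, $\pi$ is injective on $UZ$ and $\bV_i\cap\pi(YZ^{-1})=\pi(U)$. Thus $\pi$ maps the bags of the star on $V_iZ$ that meet $Y$ bijectively onto the bags of the filled star that meet $\pi(Y)$, preserving all intersections between them. Use the same partitions on corresponding bags. Then the two star models induce the same partition of $Z$ whenever $\KK\subset Y$. By (\ref{e.fixed}), the total variation distance between $\bPhi_i(\nu_i)$ and $\mu_i$ is at most $\eta\delta_i$.

Now let $\UU$ be an increasing set of partitions that is neither empty nor everything. It contains the one-block partition, and does not contain the partition into singletons. Hence
$$
(\mu_i\vee\omega)(\UU)=\mu_i(\UU)+\eta\bigl(1-\mu_i(\UU)\bigr)\geq\mu_i(\UU)+\eta\delta_i\geq\bPhi_i(\nu_i)(\UU),
$$
which proves (\ref{e.super}).

\smallskip
\noindent{\it Conclusion.} Fix a filling that satisfies (\ref{e.super}). We show by induction on $n$ that $\bmu_i^{\,n}\preceq\mu_i\vee\omega$ for all $i$. This is trivial for $n=0$. If it holds for $n$, then
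$$
\lambda\vee\bmu_j^{\,n}\vee\bmu_k^{\,n}\preceq\lambda\vee\omega\vee\omega\vee\mu_j\vee\mu_k\preceq\nu_i,
$$
so (\ref{e.rec}) and (\ref{e.super}) give it for $n+1$. Consequently, in $\bG$, the partition of $Z$ induced by all hubs within distance $2n$ of $C$ has law
$$
\lambda\vee\bmu_1^{\,n}\vee\bmu_2^{\,n}\vee\bmu_3^{\,n}\preceq\lambda^+\vee\mu_1\vee\mu_2\vee\mu_3.
$$
The right side is (\ref{e.total}). Since $o\in Z$ and $F\subset Z$, letting $n\to\infty$ and using (\ref{e.enh}) finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.filling}]
Choose $\gamma>\max_i\gr(V_i)$ with $2\gamma<\kappa-\kappa'$, and then $K_1$ such that $|V_i\cap B(r)|\leq K_1e^{\gamma r}$ for all $r$ and $i$. Since $\gamma<\kappa$, condition (\ref{e.sparse}) holds.

Take $Z$ from Lemma~\ref{l.bags} with $F=\emptyset$, and let $D$ be its diameter in the word metric. All bags in all fillings have diameter at most $D$. Fix an integer $R$ so large that
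\begin{equation}\label{e.R}
|Z|\,K_1e^{\gamma(2R+3D)}\cdot Ke^{-(\kappa-\kappa')R}\leq\tfrac12.
\end{equation}
Write $\btau:=\tau_p^{\bG}$, and let $\bB(r)=\pi(B(r))$ be the ball of radius $r$ in $\bG$. Every element of $\bG$ has a preimage of the same length. So Proposition~\ref{p.local}, applied with $F=B(R+D)$, and Fact (c) show that all deep fillings satisfy
\begin{gather}
\btau(x)\leq Ke^{-\kappa|x|}\qquad\text{for }x\in\bB(R+D),\label{e.near}\\
\bigl|\bV_i\cap\bB(2R+3D)\bigr|\leq K_1e^{\gamma(2R+3D)}\qquad\text{for }i=1,2,3.\label{e.count}
\end{gather}
Fix such a filling. The rest of the proof takes place in $\bG$.

Let $|x|>R+D$. We will find a small set that separates $o$ from $x$. The bag of $C$ meets $\bB(R)$, while the bag of $xC$ does not. Hence, on the geodesic from $C$ to $xC$, there are consecutive hubs $h=yC$ and $h'$ such that $Z_h$ meets $\bB(R)$ and $Z_{h'}$ does not. Let $v=y\bV_i$ be the factor vertex between them, and set
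$$
\Sigma:=\{w\in W_v:\ R<|w|\leq R+D\}.
$$
By Lemma~\ref{l.paths}(i), any path from $o$ to $x$ visits $Z_h\subset W_v\cap\bB(R+D)$, and then visits $Z_{h'}\subset W_v\setminus\bB(R)$. By Lemma~\ref{l.paths}(ii), its consecutive visits to $W_v$ are at distance at most $D$ from each other. Therefore the path meets $\Sigma$, and the BK inequality gives
\begin{equation}\label{e.BK}
\btau(x)\leq\sum_{w\in\Sigma}\btau(w)\,\btau(w^{-1}x).
\end{equation}

Each $w\in\Sigma$ can be written as $w=yuz$, with $u\in\bV_i$ and $z\in\pi(Z)$. Here $|z|\leq D$, and $|y|\leq R+D$ because $y\in Z_h$. Thus $|u|\leq2R+3D$, and (\ref{e.count}) shows that $|\Sigma|\leq|Z|K_1e^{\gamma(2R+3D)}$. Together with (\ref{e.near}) and (\ref{e.R}), this yields
\begin{equation}\label{e.half}
\sum_{w\in\Sigma}\btau(w)\,e^{\kappa'|w|}\leq\tfrac12.
\end{equation}

Finally, for $t>0$, consider the finite number
$$
M_t:=\sup_{x\in\bG}\ \btau(x)\,e^{\kappa'\min\{|x|,t\}}.
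$$
The terms with $|x|\leq R+D$ are at most $K$, by (\ref{e.near}). The other terms are at most $M_t/2$, by (\ref{e.BK}), (\ref{e.half}) and the inequality $\min\{|x|,t\}\leq|w|+\min\{|w^{-1}x|,t\}$. Hence $M_t\leq K$, and we can let $t\to\infty$.
\end{proof}

\section{Construction of the sparse splittings}\label{s.split}

\begin{proof}[Proof of Proposition \ref{p.split}]
Choose involutions $a\in A_1\setminus C$ and $b\in A_2\setminus C$ that commute with $C$. Choose also an element $d\notin C$ in the given copy of $\Z_2^{n+3}$ in $A_3$, and put $C_1:=\langle C,d\rangle\cong\Z_2^{n+1}$. By the universal property of amalgams,
\begin{equation}\label{e.fold}
G=(A_1*_CC_1)*_{C_1}(A_2*_CC_1)*_{C_1}A_3.
\end{equation}

To make the factors sparse, we apply an automorphism. Let $m$ be a large integer, and $g:=(ba)^m$. Since $g$ commutes with $C$, there is an endomorphism $\varphi$ of $G$ that is the identity on $A_1$ and $A_2$, and is conjugation by $g$ on $A_3$. It fixes $g$, so it has an inverse, defined in the same way with $g^{-1}$. Applying $\varphi$ to (\ref{e.fold}) gives $G=V_1*_{C'}V_2*_{C'}V_3$, where
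$$
c:=gdg^{-1},\qquad C':=\langle C,c\rangle\cong\Z_2^{n+1},\qquad V_3:=gA_3g^{-1},
$$
and $V_i:=\langle A_i,c\rangle\cong A_i*_CC'$ for $i=1,2$.

\smallskip
\noindent{\it Growth rates.} The group $V_3$ is finite, so $\gr(V_3)=0$. Let $i\in\{1,2\}$. Since $c$ is an involution commuting with $C$, every $x\in V_i$ can be written as
$$
x=x_0\,c\,x_1\,c\cdots c\,x_k,\qquad x_0,\dots,x_k\in A_i,\quad x_1,\dots,x_{k-1}\notin C.
$$
We count syllables with respect to the original splitting $A_1*_CA_2*_CA_3$. We have $c=bwb$, where $w:=a(ba)^{m-1}d(ab)^{m-1}a$ is a reduced product of $4m-1$ syllables that begins and ends with $a$. So, for $k\geq1$,
$$
x=(x_0b)\,w\,(bx_1b)\,w\cdots w\,(bx_{k-1}b)\,w\,(bx_k).
$$
Let $1\leq j\leq k-1$. If $i=1$, then $bx_jb$ is a reduced product of three syllables. If $i=2$, then $bx_jb$ is a single syllable in $A_2\setminus C$, because $b$ commutes with $C$. In both cases, the product from the first $w$ to the last $w$ is reduced. Therefore
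$$
\|x\|\geq(4m-1)k-4\geq3mk-4.
$$
On the other hand, $\|x\|\leq\ell|x|$, where $\ell:=\max_{s\in S}\|s\|$ does not depend on $m$. Hence the elements of $V_i\cap B(r)$ have $k\leq(\ell r+4)/(3m)$. There are at most $|A_i|^{k+1}$ elements for each $k$, so
$$
\gr(V_i)\leq\frac{\ell\log|A_i|}{3m}.
$$
This is less than $\eps$ for large $m$, which we now fix.

\smallskip
\noindent{\it Fillings.} Let $E\subset G\setminus\{o\}$ be finite. We take $N_3=\{o\}$, and construct $N_i$ for $i=1,2$. An amalgam of finite groups has a free subgroup of finite index \cite[Section II.2.6]{Serre}, and in particular it is residually finite. Since $[A_i:C]\geq4$ and $[C':C]=2$, a torsion-free subgroup of $V_i$ of finite index $t$ is free of rank
$$
1+t\Bigl(\frac1{|C|}-\frac1{|A_i|}-\frac1{|C'|}\Bigr)\geq1+\frac t{4|C|}.
$$
So we can choose a free normal subgroup $H_i\lhd V_i$ of finite index that is disjoint from $E$ and has rank at least $3\cdot2^{n+1}$. Let $N_i$ be the subgroup generated by the squares of the elements of $H_i$. It is normal in $V_i$, has finite index, is disjoint from $E$, and meets $C'$ trivially.

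The quotient $H_i/N_i$ is a vector space over the field with two elements, of dimension at least $3\cdot 2^{n+1}$. The group $C'$ acts on it by conjugation. A linear involution $\sigma$ of such a space satisfies $(\sigma+1)^2=0$, so its fixed subspace has at least half of the dimension. Applying this successively to the $n+1$ commuting generators of $C'$, we find a copy of $\Z_2^3$ in $H_i/N_i$ that commutes with $C'$. It meets $C'$ trivially, because $H_i$ is torsion-free.

Thus, in each of the finite groups $\bV_1$ and $\bV_2$, the subgroup $C'$ lies in a copy of $\Z_2^{n+4}$. In $\bV_3=gA_3g^{-1}$, it lies in a copy of $\Z_2^{n+3}$. Listing $\bV_1$ last, we get an amalgam of level $n+1$.
\end{proof}

\section{Percolation on the limit group}\label{s.limit}

\begin{proof}[Proof of Theorem \ref{t.main}]
Let $G_0:=\Z_2^3*\Z_2^3*\Z_2^3$, generated by its nine standard involutions. It is an amalgam of level $0$. For integers $0\leq k\leq n$, set
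$$
p_{k,n}:=1-2^{-k}+2^{-n-1}\in(0,1).
$$
We construct quotients $G_0\to G_1\to G_2\to\cdots$ and constants $K_k,\kappa_k>0$, such that $G_n$ is an amalgam of level $n$ over a subgroup $C_n$, the map $G_n\to G_{n+1}$ embeds $C_n$ into $C_{n+1}$, and
\begin{equation}\label{e.induct}
\tau^{G_n}_{p_{k,n}}(x)\leq K_k\exp\bigl(-\kappa_k(1+2^{-n})|x|\bigr)\qquad\text{for all }k\leq n\text{ and }x\in G_n.
\end{equation}

Suppose that $G_n$ has been constructed, and that (\ref{e.induct}) holds for all $k<n$. Lemma~\ref{l.finite} provides $K_n$ and $\kappa_n$ such that it also holds for $k=n$. Apply Proposition~\ref{p.split} to $G_n$, with $\eps:=2^{-n-2}\min_{k\leq n}\kappa_k$. For each $k\leq n$, apply Theorem~\ref{t.filling} to the resulting splitting, with
$$
q=p_{k,n},\qquad p=p_{k,n+1},\qquad\kappa=\kappa_k(1+2^{-n}),\qquad\kappa'=\kappa_k(1+2^{-n-1}).
$$
These $n+1$ conclusions hold simultaneously for all deep fillings. By Proposition~\ref{p.split}, one of those fillings has level $n+1$, and we take it to be $G_{n+1}$. This completes the induction.

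Let $\Gamma$ be the quotient of $G_0$ by the increasing union of the kernels of the maps $G_0\to G_n$.

\smallskip
\noindent{\it The group $\Gamma$ has one end.} Each $C_n$ embeds into all later groups, and hence into $\Gamma$. In particular, $\Gamma$ is infinite. If it had more than one end, then by Stallings' theorem \cite{Sta} it would split non-trivially over a finite subgroup, of order $M$, say. So it would act on a tree without inversions and without a global fixed vertex, with all edge stabilizers of order $M$. Take $n$ with $2^n>M$. Then $C_n$ fixes no edge, so it fixes at most one vertex. The images in $\Gamma$ of the three factors of $G_n$ are finite, so each of them fixes a vertex. They all contain $C_n$, so this must be the same vertex for all three. But these three subgroups generate $\Gamma$, which is a contradiction.

\smallskip
\noindent{\it Exponential decay.} Fix $p<1$, and take $k$ with $p\leq1-2^{-k}$. Let $x\in\Gamma$ and $r\geq|x|$. Every relation of $\Gamma$ holds in $G_n$ for all large $n$. So, for large $n$, the balls of radius $r$ in the Cayley graphs of $G_n$ and $\Gamma$ coincide. By (\ref{e.induct}), the probability that $o\lra x$ inside this ball is at most $K_ke^{-\kappa_k|x|}$. Letting $r\to\infty$, we get
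\begin{equation}\label{e.Gamma}
\tau^\Gamma_p(x)\leq K_ke^{-\kappa_k|x|}\qquad\text{for all }x\in\Gamma.
\end{equation}

Now let $X$ have bounded degrees, and let $f:X\to\Gamma$ be a quasi-isometry. For each edge $e=\{x,y\}$ of $X$, choose a geodesic $L_e$ from $f(x)$ to $f(y)$ in the Cayley graph of $\Gamma$. For each vertex $x$, let $L_x$ be the union of the $L_e$ over the edges $e$ at $x$. The fibers of $f$ have bounded size, so both families $(L_e)$ and $(L_x)$ satisfy the hypothesis of Lemma~\ref{l.compare} with some $\ell$. Keep the subgraphs that correspond to the open edges, or to the open sites, of $X$. If $x\lra y$ in $X$, then the kept subgraphs connect $f(x)$ to $f(y)$. Hence, in both models,
$$
\Pr_p(x\lra y)\leq\tau^\Gamma_{\psi_\ell(p)}\bigl(f(x)^{-1}f(y)\bigr).
$$
Since $\psi_\ell(p)<1$, the bound (\ref{e.main}) follows from (\ref{e.Gamma}).

Finally, let $X$ be any Cayley graph of $\Gamma$. A one-ended group has superlinear growth, so $p_c<1$ by \cite{DGRSY}. Let $p\in(p_c,1)$. If the infinite cluster were unique, then the Harris inequality would give $\Pr_p(x\lra y)\geq\Pr_p(o\lra\infty)^2>0$ for all $x,y$, contradicting (\ref{e.main}). By \cite{NS}, there are a.s.~infinitely many infinite clusters.
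\end{proof}

\begin{proof}[Proof of Corollary \ref{c.HD}]
Consider a free probability measure preserving action of $\Gamma$, and let $A_1,A_2,A_3$ be the images in $\Gamma$ of the factors of $G_n$. The orbits of $C_n$ can be connected by a graphing of cost $1-2^{-n}$. For each $i$, joining the $C_n$-orbits inside every $A_i$-orbit costs less than $2^{-n}$ more. So the action has cost at most $1+2^{1-n}$ for all $n$. For an infinite group, the first $\ell^2$-Betti number is at most the cost minus one \cite{Gab02}. Hence it vanishes for $\Gamma$, which means that all harmonic Dirichlet functions on its Cayley graphs are constant \cite{BV}.

When Bernoulli bond percolation on a Cayley graph has infinitely many infinite clusters, a.s.~each of them has infinitely many ends \cite{LS} and carries non-constant harmonic Dirichlet functions \cite[Section 4]{BLS}. By Theorem~\ref{t.main}, this applies to all $p\in(p_c,1)$.
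\end{proof}

\begin{proof}[Proof of Corollary \ref{c.Ising}]
Put $p:=1-e^{-2\beta}$. In the random-cluster representation of the Ising model, the random-cluster measures lie stochastically between Bernoulli$(p/(2-p))$ and Bernoulli$(p)$ bond percolation \cite{GrimmRC}. The upper bound gives $\langle\sigma_x\sigma_y\rangle^{\rm free}_\beta\leq\Pr_p(x\lra y)$, which decays exponentially by (\ref{e.main}). The lower bound and $p_c<1$ give $\langle\sigma_o\rangle^+_\beta>0$ for large $\beta$, so $\beta_c<\infty$. In the average of the plus and minus states, the two-point function equals $\langle\sigma_x\sigma_y\rangle_\beta^+\geq(\langle\sigma_o\rangle_\beta^+)^2$, which is bounded away from zero when $\beta>\beta_c$.
\end{proof}

\end{document}
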